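\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\uP}{\overline{\mathbb P}}
\newcommand{\uE}{\overline{\mathbb E}}
\newcommand{\Taut}{\operatorname{Taut}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Topological mixing in rational billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every translation surface without an affine circle factor is
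topologically mixing in almost every direction. A surface with such a
factor is topologically mixing in no direction. This determines the
rational polygons whose billiard flow is topologically mixing on almost
every invariant surface. They include the regular $n$-gons with
$n\ne3,4,6$ and all but four rational triangles. The proof rests on the
theorem of Zhang and Zhou that a minimal system with dense asymptotic
pairs is mixing. We obtain such pairs from two adjacent separatrices,
which in almost every direction are quasi-generic for the product
measure. The main step is a non-concentration theorem for spectral
measures at most scales. It also gives a new proof of weak mixing in
rational billiards.
\end{abstract}
\maketitle

\section{Introduction}

The phase space of the billiard in a rational polygon splits into
invariant surfaces, on which the motion is a directional flow on a
translation surface. Zemlyakov and Katok \cite{ZK75} proved that this
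flow is minimal in all but countably many directions. Kerckhoff, Masur
and Smillie \cite{KMS86} proved that it is uniquely ergodic in almost
every direction. By a theorem of Katok \cite{K80}, it is never mixing
for the area measure.

Avila and Forni \cite{AF07} established weak mixing for almost every
translation surface of genus at least two. Surfaces coming from polygons
form a null set, so billiards require results on individual surfaces.
Avila and Delecroix \cite{AD16} treated Veech surfaces. Arana-Herrera,
Chaika and Forni \cite[Theorem~1.1]{ACF24} showed that a surface is
weakly mixing in almost every direction exactly when it has no
\emph{circle factor}, that is, no nonconstant affine map to $\R/\Z$.

Katok's theorem does not exclude topological mixing, but much less is
known about this property. Answering a question of Boshernitzan, Chaika
\cite{C12} constructed a topologically mixing interval exchange. Chaika
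and Fickenscher \cite{CF15} proved that topological mixing is residual
in nondegenerate Rauzy classes on at least four letters, and deduced
that certain $L$-shaped tables have a topologically mixing direction.
These constructions leave open whether a given rational polygon, for
instance the regular pentagon, is topologically mixing in a typical
direction. We settle this for all rational polygons and all translation
surfaces.

\begin{thm}\label{thm:main}
Every translation surface without a circle factor is topologically
mixing in almost every direction.
\end{thm}

All translation surfaces in this paper are compact and connected, and
their area measure $\mu$ has mass one. A directional flow is
\emph{topologically mixing} if, for all nonempty open sets $U,V$ and all
sufficiently large $t$, some nonsingular trajectory of length $t$ starts
in $U$ and ends in $V$.

Polygons are assumed to be simply connected. A polygon is \emph{almost
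integrable} if it is drawn on the grid generated by reflections of a
rectangle, or of a triangle with angle ratios $(1,1,1)$, $(1,1,2)$ or
$(1,2,3)$.

\begin{cor}\label{cor:billiards}
The billiard flow in a rational polygon $P$ is topologically mixing on
almost every invariant surface if and only if neither of the following
holds:
\begin{enumerate}
\item $P$ is almost integrable.
\item After a rotation, all sides of $P$ are horizontal or vertical, and
the horizontal sides have commensurable lengths.
\end{enumerate}
\end{cor}

Thus the regular $n$-gon has this property for $n\ne3,4,6$. So does
every rational triangle other than the three above and the one with
angle ratios $(1,1,4)$.

Our starting point is a recent theorem of Zhang and Zhou \cite{ZZ26}: a
minimal homeomorphism whose asymptotic pairs are dense is topologically
mixing. They show that a limit of graphs of iterates fills the whole
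square as soon as its sections meet pairwise, and they apply this to
systems with uniformly positive entropy. Translation flows have zero
entropy, but their singularities supply finitely many orbits of
asymptotic pairs. Call two outgoing separatrices $\gamma_1,\gamma_2$ in a
given direction \emph{adjacent} if they leave the same cone point at an
angle of $2\pi$. They are the left and right continuations of one
incoming separatrix, so they share their past. It is therefore enough to
prove that the single curve $(\gamma_1(t),\gamma_2(t))$ is dense in the
square of the surface. Put
\begin{equation}\label{eq:empirical}
\lambda_R=\frac1R\int_0^R\delta_{(\gamma_1(t),\gamma_2(t))}\,dt .
\end{equation}
The pair is \emph{quasi-generic} if $\lambda_{R_j}\to\mu\times\mu$
weakly for some $R_j\to\infty$. Theorem~\ref{thm:main} is contained in
the following statement.

\begin{thm}\label{thm:equiv}
For a translation surface $M$, the following conditions are equivalent:
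\begin{enumerate}
\item $M$ has no circle factor.
\item In almost every direction, some pair of adjacent separatrices is
quasi-generic.
\item The topologically mixing directions form a residual set of full
measure.
\item Some direction is topologically mixing.
\end{enumerate}
\end{thm}

Weak mixing controls almost every pair of trajectories, but not a
prescribed pair. To prove (2), we first use equidistribution in the
space of surfaces with two marked points. This gives quasi-genericity
for almost every surface in the orbit closure of $M$. After
renormalizing $M$ by the Teichm\"uller flow, we therefore see a well
distributed pair of separatrices. However, a test function on $M$
oscillates very fast in the vertical direction of the renormalized
surface. We split it into frequency windows of unit length. In each
window, a small displacement of the two trajectories changes their
correlation essentially by a phase only. The modulus of this correlation
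can thus be computed from a random pair, and it is small provided that
the spectral measure is spread out inside most windows.

This last property is stronger than weak mixing. For a finite measure
$\sigma$ on $\R$ and $0<r\le1$, put
\begin{equation}\label{eq:Q}
Q_{r,k}(\sigma)=\sup_{J\subset[k,k+2],\ |J|\le r}\sigma(J),
\qquad Q_r(\sigma)=\sum_{k\in\Z}Q_{r,k}(\sigma),
\end{equation}
where $J$ runs over intervals. Let $\sigma^{(\tau)}$ be the image of
$\sigma$ under multiplication by $e^\tau$.

\begin{thm}\label{thm:spectral}
Let $M$ have no circle factor, and let $f$ be a Lipschitz function on
$M$ of mean zero. Let $\sigma_\theta$ be its spectral measure for the
flow in direction $\theta$. Then
\[
\lim_{r\to0}\ \limsup_{T\to\infty}\ \frac1T\int_0^T\!\!\int_0^{2\pi}
Q_r\bigl(\sigma_\theta^{(\tau)}\bigr)\,d\theta\,d\tau=0 .
\]
\end{thm}

\begin{rem}\label{rem:wm}
\begin{enumerate}
\item Every atom of $\sigma$ has mass at most $Q_r(\sigma^{(\tau)})$.
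Applying Theorem~\ref{thm:spectral} to a countable dense family of
functions, we recover weak mixing in almost every direction. The weak
mixing theorem of \cite{ACF24} is not used in the proof.
\item As in \cite{AF07,AD16,ACF24}, the proof plays the criterion of
Veech \cite{V84} against the expansion of the Kontsevich--Zorich
cocycle. The restriction to a rational subbundle without zero exponents
is taken from \cite{ACF24}. The additional ingredient here is to weight
each integer cohomology class by a Fourier coefficient of $f$. A Bessel
inequality for these weights replaces the counting of candidate
eigenvalues.
\end{enumerate}
\end{rem}

Section~\ref{sec:prelim} collects the results that we quote. In
Section~\ref{sec:mixing} we reduce topological mixing to the density of
one pair of separatrices. Section~\ref{sec:approx} estimates the weights
just mentioned, and Section~\ref{sec:spectral} deduces
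Theorem~\ref{thm:spectral}. Theorem~\ref{thm:equiv} and
Corollary~\ref{cor:billiards} are proved in Section~\ref{sec:pairs}.
Section~\ref{sec:questions} contains two questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions}
Let $N$ be a translation surface with holomorphic form
$\omega=dx+i\,dy$ and zero set $\Sigma$. We write $\phi_t$ for its
vertical flow and $\psi_t$ for its horizontal flow. Norms and inner
products of functions are those of $L^2(\mu)$ unless indicated
otherwise. The spectral measure $\sigma$ of $f$ is defined by
$\langle f\circ\phi_t,f\rangle=\int e^{i\beta t}\,d\sigma(\beta)$.

Fix a rectangle in $\R^2$ that contains the origin and has horizontal
and vertical sides of lengths $u$ and $t$. Develop it into $N$, sending
the origin to $p$. Flowing the horizontal separatrices vertically shows
that
\begin{equation}\label{eq:rect}
\mu\{p:\text{the rectangle meets }\Sigma\}\le Cut,
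\end{equation}
where $C$ depends only on the genus.

Let $\eta_N(w)$ be the harmonic form in the class $w\in H^1(N;\R)$. Its
$L^2$ norm is the \emph{Hodge norm} $\|w\|_N$. The classes $[dx],[dy]$
are an orthonormal basis of the \emph{tautological plane} $\Taut(N)$.
We write $w^\perp$ for the component of $w$ in the symplectic complement
of $\Taut(N)$, which is also its orthogonal complement. The surface has
a circle factor if and only if $\Taut(N)$ contains a nonzero integer
class. In particular, tori and their translation covers have one.

For $A\in G=\mathrm{SL}(2,\R)$, we regard $AN$ as a new translation
structure on the same surface. Then $\mu$, $\Taut$ and $w^\perp$ do not
depend on $A$, and
\begin{equation}\label{eq:lip}
\|A\|^{-1}\|w\|_N\le\|w\|_{AN}\le\|A\|\,\|w\|_N ;
\end{equation}
see \cite{F02}. We write $r_\theta$ for the rotation by $\theta$, and
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
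h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]

Let $K$ be a compact subset of a stratum. By compactness there is
$C=C(K)$ with the following properties for $N\in K$. The surface is a
union of at most $C$ Euclidean triangles of diameter at most $C$.
Nonzero integer classes have Hodge norm at least $1/C$. Every path
$\gamma$ of flat length $|\gamma|$ satisfies
\begin{equation}\label{eq:path}
\Bigl|\int_\gamma\eta_N(w)\Bigr|\le C(1+|\gamma|)\,\|w\|_N .
\end{equation}
The value of $C$ may change from line to line.

\subsection{Orbit closures}
In the rest of the paper, except in Section~\ref{sec:proofs}, $M$ is a
surface without a circle factor. By Eskin, Mirzakhani and Mohammadi
\cite{EM18,EMM15}, the closure of $GM$ is an affine invariant
submanifold carrying an ergodic $G$-invariant probability measure $\nu$
of Lebesgue class. We remove its self-intersection locus, a closed
invariant null set that misses $GM$, and call the remainder $\cM$. Put
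\[
M_{s,\tau}=g_\tau h_sM\qquad(0\le s\le1,\ \tau\ge0).
\]
On $M$, the vertical and horizontal flows of $M_{s,\tau}$ have
velocities $e^\tau(-s,1)$ and $(e^{-\tau},0)$. By
\cite[Theorem~2.10]{EMM15},
\begin{equation}\label{eq:emm}
\frac1T\int_0^T\!\!\int_0^1\delta_{M_{s,\tau}}\,ds\,d\tau
\longrightarrow\nu .
\end{equation}
The analogous statement holds for every surface, with or without marked
points.

Choose $(s,\tau)$ uniformly in $[0,1]\times[0,T]$. We write $\uP$ and
$\uE$ for the upper limits of probabilities and expectations as
$T\to\infty$. For open $\mathcal O\subset\cM$ and $\ell>0$,
\begin{equation}\label{eq:visits}
\uP(M_{s,\tau}\notin\mathcal O)\le1-\nu(\mathcal O),\qquad
\uP(M_{s,\ell\lfloor\tau/\ell\rfloor}\notin\mathcal O)
\le1-\nu(\mathcal O).
\end{equation}
For the second inequality, note that a weak limit $\nu'$ of the discrete
averages is $g_\ell$-invariant and satisfies
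$\ell^{-1}\int_0^\ell(g_t)_*\nu'\,dt=\nu$. By Moore's theorem $\nu$ is
ergodic for $g_\ell$, so $\nu'=\nu$.

Project the tangent bundle of $\cM$ to absolute cohomology, and let $W$
be the real bundle given by the sum of its Galois conjugates. We need
the following facts, due to Wright \cite[Theorem~1.5]{W14} and Filip
\cite[Corollary~1.3]{F17}.

\begin{thm}\label{thm:bundle}
The subspace $W_N\subset H^1(N;\R)$ is locally constant on $\cM$, is
defined over $\mathbb Q$, and contains $\Taut(N)$. The
Kontsevich--Zorich cocycle on $W$ has no zero Lyapunov exponent with
respect to $\nu$.
\end{thm}

Let $\cM^{*2}$ be the space of surfaces in $\cM$ with two distinct
regular marked points. Its affine measure $\nu^{*2}$ is obtained by
choosing $N$ according to $\nu$ and the points according to
$\mu\times\mu$. The next statement is the case of two points in the
classification of Apisa and Wright
\cite[Theorems~1.2 and~1.3, Section~3.1]{AW21}. It incorporates the
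finiteness of periodic points \cite{EFW18} and M\"oller's minimal
quotient \cite{M06}.

\begin{thm}\label{thm:marked}
Let $N\in\cM$ have a dense orbit and not be a torus cover. There are a
finite set $Z\supset\Sigma$, a translation covering
$\chi:N\to N_{\min}$ onto a surface of genus at least two, and a map
$\iota$ of $N_{\min}$, which is either the identity or an involution
with derivative $-1$, with the following property. If $p,q\notin Z$ and
$\chi(q)\notin\{\chi(p),\iota\chi(p)\}$, then the $G$-orbit of $(N,p,q)$
is dense in $\cM^{*2}$.
\end{thm}

\section{Mixing}\label{sec:mixing}

We use the theorem of Zhang and Zhou in the following form.

\begin{thm}[{\cite[Corollary~3.4]{ZZ26}}]\label{thm:zz}
Let $T$ be a minimal homeomorphism of a compact metric space $(X,d)$.
If the pairs $(x,y)$ with $d(T^{-n}x,T^{-n}y)\to0$ as $n\to\infty$ are
dense in $X^2$, then $T$ is topologically mixing.
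\end{thm}

\begin{prop}\label{prop:criterion}
Let $N$ have no vertical saddle connection. Suppose that
$\{(\gamma_1(t),\gamma_2(t)):t>0\}$ is dense in $N^2$ for some adjacent
upward separatrices $\gamma_1,\gamma_2$. Then the vertical flow is
topologically mixing.
\end{prop}

\begin{proof}
Let $X_0$ be the set of nonsingular vertical trajectories $\R\to N$, and
let $X$ be its closure under uniform convergence on compact sets. This
is a compact metrizable space, on which the shifts $T_t$ form a
continuous flow. An element of $X$ moves upward at unit speed and meets
$\Sigma$ at most once. Moreover,
\begin{equation}\label{eq:lift}
\xi_n\in X,\quad\xi\in X_0,\quad\xi_n(0)\to\xi(0)
\quad\Longrightarrow\quad\xi_n\to\xi .
\end{equation}
In the absence of saddle connections, every infinite half-trajectory is
dense in $N$ \cite{ZK75}. By \eqref{eq:lift}, the flow on $X$ is
minimal. Hence $T_{t_0}$ is minimal for all but countably many $t_0$.
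Fix such a $t_0>0$.

Between $\gamma_1$ and $\gamma_2$ lies an incoming separatrix at angle
$\pi$ from each. Nonsingular trajectories approaching it from the two
sides converge to paths $\xi_1,\xi_2\in X$. These agree on
$(-\infty,0]$ and equal $\gamma_1,\gamma_2$ on $[0,\infty)$. Each pair
$(T_t\xi_1,T_t\xi_2)$ is backward asymptotic. By the hypothesis and
\eqref{eq:lift}, these pairs are dense in $X^2$. Theorem~\ref{thm:zz}
shows that $T_{t_0}$ is topologically mixing.

Let $U,V\subset X$ be nonempty and open. Choose $\rho>0$ and a nonempty
open set $V'$ with $T_uV'\subset V$ for $0\le u\le\rho$. Mixing of
$T_{t_0}$, applied to the finitely many pairs $(U,T_{-j\rho}V')$ with
$0\le j\le t_0/\rho$, shows that $U\cap T_{-t}V\ne\varnothing$ for all
large $t$. This open set meets $X_0$. Taking for $U,V$ the preimages of
open subsets of $N$ under $\xi\mapsto\xi(0)$ finishes the proof.
\end{proof}

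\section{Approximate eigenfunctions}\label{sec:approx}

Fix a base point $p_0$. For $v\in H^1(N;\Z)$, define
\[
e_{v,N}(p)=\exp\Bigl(2\pi i\int_{p_0}^p\eta_N(v)\Bigr).
\]
We omit $N$ when it is clear. If $v^\perp$ were zero, $e_v$ would be an
eigenfunction in every direction. We show that a fixed function
correlates little with those $e_v$ for which $v^\perp$ is short.

In this section $f\in L^2(M)$ has mean zero and norm one. Let
$\Lambda=W_M\cap H^1(M;\Z)$. For $N=AM$ and $0<\eps\le1$, put
\[
c_v(N)=|\langle f,e_{v,N}\rangle|,\qquad
E_\eps(N)=\sum_{v\in\Lambda,\ \|v^\perp\|_N\le\eps}c_v(N)^2 .
\]
Note that $c_0(N)=0$.

\subsection{A Bessel inequality}
Let $V_N=\{v\in H^1(N;\Z):\|v^\perp\|_N\le1\}$. In the next two lemmas,
$K\subset\cM$ is compact and $C$ depends only on $K$.

\begin{lem}\label{lem:bessel}
Let $N\in K$ and $F\in L^2(N)$.
\begin{enumerate}
\item We have $\sum_{v\in V_N}|\langle F,e_v\rangle|^2\le C\|F\|^2$.
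\item Let $w\mapsto\beta_w$ be a linear map from $H^1(N;\R)$ to real
functions with $\|\beta_w\|_\infty\le L\|w\|_N$, and let $\rho>0$. There
are $b_v\ge0$ with $\sum_{v\in V_N}b_v^2\le CL^2e^{CL\rho}\|F\|^2$ and
\[
|\langle F,e_v(e^{i\beta_w}-1)\rangle|\le b_v\|w\|_N
\qquad(v\in V_N,\ \|w\|_N\le\rho).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $F$ is supported in one Euclidean triangle of
diameter at most $C$, with flat coordinate $z\in\R^2$. There, up to a
constant of modulus one,
\[
e_v(z)=e^{2\pi i\,\xi_v\cdot z}\exp\Bigl(i\sum_jt_j(v)\varphi_j(z)\Bigr).
\]
Here $\xi_v\in\R^2$ is the tautological part of $v$, the numbers
$t_j(v)\in[-1,1]$ are the coordinates of $v^\perp$ in an orthonormal
basis, and $|\varphi_j|\le C$ by \eqref{eq:path}. The classes $v\in V_N$
with $\xi_v$ in a given unit disc lie in a Hodge ball of radius $2$, so
there are at most $C$ of them. The Plancherel--P\'olya inequality
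therefore gives
\[
\sum_{v\in V_N}\Bigl|\int H(z)e^{-2\pi i\,\xi_v\cdot z}\,dz\Bigr|^2
\le C\|H\|^2
\]
for $H$ supported in the triangle. Expand the second exponential in a
power series and apply this to $H=F\varphi_{j_1}\cdots\varphi_{j_n}$.
The terms of order $n$ have $\ell^2$ norm at most $C^{n+1}\|F\|/n!$, and
(1) follows.

(2) Let $\beta_1,\ldots,\beta_d$ correspond to an orthonormal basis of
$H^1(N;\R)$, and put
\[
b_v=\sum_{n\ge1}\frac{\rho^{n-1}}{n!}\sum_{j_1,\ldots,j_n}
|\langle F\beta_{j_1}\cdots\beta_{j_n},e_v\rangle| .
\]
Expanding $e^{i\beta_w}-1$ gives the required inequality. By (1), the
$\ell^2$ norm of $(b_v)$ is at most $C\,dL\,e^{dL\rho}\|F\|$.
\end{proof}

\begin{lem}\label{lem:compare}
Let $N\in GM$ and $N'=AN$ both lie in $K$, and let $\|A\|\le D$. There
are $b_v\ge0$ with $\sum_vb_v^2\le C$ such that
\[
c_v(N')\le c_v(N)+D^2\|v^\perp\|_N\,b_v
\qquad\text{whenever }\|v^\perp\|_N\le D^{-2}.
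\]
\end{lem}

\begin{proof}
Put $\beta_w(p)=2\pi\int_{p_0}^p(\eta_{N'}(w)-\eta_N(w))$. Linear
combinations of $dx$ and $dy$ are harmonic on both surfaces, so
$e_{v,N'}=e_{v,N}\exp(i\beta_{v^\perp})$. Join $p_0$ to $p$ by a path of
length at most $C$ on $N$. Its length on $N'$ is at most $CD$, so
\eqref{eq:lip} and \eqref{eq:path} give
$\|\beta_w\|_\infty\le CD^2\|w\|_N$. Apply Lemma~\ref{lem:bessel}(2)
with $\rho=D^{-2}$.
\end{proof}

\subsection{Expansion of the Hodge norm}
For an integer $q\ge2$, put $\ell=\frac12\log q$ and
$B_j=g_\ell h_{j/q}$ for $0\le j<q$. Define a continuous function on
$\cM$ by
\[
\kappa_q(N)=\sup_{0\ne w\in W_N}\ \frac1q\sum_{j=0}^{q-1}
\frac{\|w\|_N}{\|w\|_{B_jN}} .
\]

\begin{lem}\label{lem:contract}
There is an absolute constant $C_0\ge1$ with $\kappa_q\le C_0$ for all
$q$. For $\nu$-almost every $N$, we have
$\sup_{|u|\le1}\kappa_q(h_uN)\to0$ as $q\to\infty$.
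\end{lem}

\begin{proof}
Fix $N$ and a unit vector $w\in W_N$. The function
$\Phi_w(A)=\|w\|_{AN}^{-1}$ is defined on the hyperbolic plane
$\mathrm{SO}(2)\backslash G$. We first check that $\Phi_w^2$ is
superharmonic, which also follows from Forni's variational formulas
\cite{F02}. Choose a real symplectic basis of homology for which the
$a$-periods of $w$ vanish, and let $\mathbf b$ be its vector of
$b$-periods. The period matrix $\Pi$ in this basis is holomorphic on the
Teichm\"uller disc, and
$\|w\|^2=\mathbf b^{\mathsf T}(\operatorname{Im}\Pi)^{-1}\mathbf b$. Thus
\[
\Phi_w^2=\min\{\mathbf a^{\mathsf T}(\operatorname{Im}\Pi)\,\mathbf a:
\mathbf a\cdot\mathbf b=1\}
\]
is a continuous infimum of harmonic functions.

It follows that $\Phi_w$ is superharmonic too. Hence
\[
m_w(t)=\frac1{2\pi}\int_0^{2\pi}\Phi_w(g_tr_\theta)\,d\theta
\]
is nonincreasing, with $m_w(0)=1$. The corresponding means of $\Phi_w^2$
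are at most one.

For almost every $N$, the surface $r_\theta N$ is Oseledets regular for
almost every $\theta$. For such $\theta$, Theorem~\ref{thm:bundle} shows
that $\Phi_w(g_tr_\theta)$ tends to $0$ or to $\infty$. By Fatou's lemma
the second case occurs on a null set. The $L^2$ bound gives uniform
integrability, so $m_w(t)\to0$. By Dini's theorem, the convergence is
uniform on the unit sphere of $W_N$.

Finally, let $|u|\le1$ and $s-u\in[j/q,(j+1)/q]$. Then
$g_\ell h_s=h_{q(s-u)-j}B_jh_u$. Also $h_s=L_sr_{-\arctan s}$, where
$L_s$ is lower triangular and bounded, so that $g_\ell L_sg_{-\ell}$ is
bounded. Thus $B_jh_u$ and $g_\ell r_{-\arctan s}$ differ by a bounded
left factor. Integrating over $s$ and using \eqref{eq:lip}, we get
$\kappa_q(h_uN)\le C_0\sup_wm_w(\ell)$. Both assertions follow.
\end{proof}

\subsection{The weight of short classes}
The proof of the next proposition is a contraction argument in the
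spirit of Eskin, Margulis and Mozes \cite{EMM98}, carried out in
$\ell^2(\Lambda)$.

\begin{prop}\label{prop:energy}
For every $a>0$, we have
$\lim_{\eps\to0}\uP\bigl(E_\eps(M_{s,\tau})>a\bigr)=0$.
\end{prop}

\begin{proof}
Fix $\delta>0$. By Lemma~\ref{lem:contract}, we can choose $q$ so that,
with $\mathcal G=\{\kappa_q<e^{-4}/C_0\}$, the open set
\[
\{N:h_uN\in\mathcal G\text{ for all }|u|\le1\}
\]
has measure greater than $1-\delta$. Put
$\zeta=\min\{1/2,1/(6\ell)\}$.

Let $j_1,j_2,\ldots$ be the digits of $s$ in base $q$, and let
$\mathcal F_i$ be generated by the first $i$ digits. Expectations $\E$
are taken over $s\in[0,1]$. Put $N_k=B_{j_k}\cdots B_{j_1}M$. Then
$M_{s,k\ell}=h_uN_k$ for some $u\in[0,1]$. By \eqref{eq:visits}, there
is a compact set $K\subset\cM$ containing $M$ such that, for
$k=\lfloor\tau/\ell\rfloor$,
\[
\uP(N_k\notin\mathcal G)\le\delta,\qquad
\uP(N_k\notin K)\le\zeta\delta .
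\]
Below, constants may depend on $q$ and $K$, but not on $\eps$ or $k$.

Let $\Omega_k$ be the set of $s$ with the following property. For every
$0\le i\le k$, at most half of $N_i,\ldots,N_k$ lie outside
$\mathcal G$, and at most a proportion $\zeta$ of them lie outside $K$.
In particular, $N_k\in K$ on $\Omega_k$. The one-sided Hardy--Littlewood
maximal inequality for sequences gives
\begin{equation}\label{eq:regular}
\uP\bigl(s\notin\Omega_{\lfloor\tau/\ell\rfloor}\bigr)\le3\delta .
\end{equation}

From now on $v$ runs over $\Lambda\setminus\{0\}$. Then
$v^\perp\in W_M$, and $v^\perp\ne0$ because $M$ has no circle factor.
Put $n_v(i)=\|v^\perp\|_{N_i}$. Let $\theta_m=e^{-4}/C_0$ if
$N_m\in\mathcal G$, and $\theta_m=C_0$ otherwise. By the definition of
$\kappa_q$, the sequence $n_v(k)^{-1}\prod_{m<k}\theta_m^{-1}$ is a
supermartingale. On $\Omega_k$ we have
$\prod_{i\le m<k}\theta_m\le Ce^{-2(k-i)}$. Therefore
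\begin{equation}\label{eq:decay}
\E\Bigl[\mathbf 1_{\Omega_k}\frac{n_v(i)}{n_v(k)}\Bigm|\mathcal F_i\Bigr]
\le Ce^{-2(k-i)}\qquad(0\le i\le k).
\end{equation}

Next we follow the weights between visits to $K$. Put $y_v(i)=c_v(N_i)$
if $n_v(i)\le1$, and $y_v(i)=0$ otherwise. Suppose that $i\ge1$ and
$N_i\in K$, and let $i'<i$ be the last earlier index with $N_{i'}\in K$.
The matrix taking $N_{i'}$ to $N_i$ has norm at most
$D=D_i=2e^{\ell(i-i')}$. We claim that there are
$\mathcal F_i$-measurable numbers $z_v(i)\ge0$ with
\begin{equation}\label{eq:step}
y_v(i)\le y_v(i')+n_v(i)^{1/2}z_v(i),\qquad
\sum_vz_v(i)^2\le CD_i^3 .
\end{equation}
If $n_v(i')>D^{-2}$, then $n_v(i)>D^{-3}$. In this case take
$z_v(i)=D^{3/2}y_v(i)$ and use Lemma~\ref{lem:bessel}(1). If
$n_v(i')\le D^{-2}$, then
\[
D^2n_v(i')\le D\,n_v(i')^{1/2}\le D^{3/2}n_v(i)^{1/2}.
\]
In this case take $z_v(i)=D^{3/2}b_v$, with $b_v$ from
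Lemma~\ref{lem:compare}. This proves \eqref{eq:step}. Put $z_v(i)=0$
when $N_i\notin K$.

If $s\in\Omega_k$ and $n_v(k)\le\eps$, summing \eqref{eq:step} gives
\begin{equation}\label{eq:sum}
c_v(N_k)\le y_v(0)+\eps^{1/2}\sum_{i=1}^k
\Bigl(\frac{n_v(i)}{n_v(k)}\Bigr)^{1/2}z_v(i).
\end{equation}
On $\Omega_k$, consecutive visits $i'<i\le k$ satisfy
$i-i'-1\le\zeta(k-i')$. Hence $i-i'\le2+2\zeta(k-i)$, and so
$D_i^3\le Ce^{k-i}$. The last inequality defines an event in
$\mathcal F_i$. Thus \eqref{eq:decay} and \eqref{eq:step} give
\[
\E\Bigl[\mathbf 1_{\Omega_k}\sum_v\frac{n_v(i)}{n_v(k)}z_v(i)^2\Bigr]
\le Ce^{-(k-i)} .
\]
By \eqref{eq:decay}, the set of $s\in\Omega_k$ with $n_v(k)\le1$ has
measure at most $Ce^{-2k}/n_v(0)$. Minkowski's inequality, applied to
\eqref{eq:sum}, now yields
\[
\E\bigl[\mathbf 1_{\Omega_k}E_\eps(N_k)\bigr]^{1/2}
\le\Bigl(\sum_vy_v(0)^2\min\Bigl\{1,\frac{Ce^{-2k}}{n_v(0)}\Bigr\}
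\Bigr)^{1/2}+C\eps^{1/2}.
\]
By Lemma~\ref{lem:bessel}(1) and dominated convergence, the sum tends to
zero as $k\to\infty$. Hence
$\limsup_k\E[\mathbf 1_{\Omega_k}E_\eps(N_k)]\le C\eps$.

Finally, let $k=\lfloor\tau/\ell\rfloor$ and $s\in\Omega_k$. Then
$M_{s,\tau}=AN_k$ with $\|A\|\le D_0=2e^\ell$. For $\eps\le D_0^{-3}$,
Lemma~\ref{lem:compare} on a larger compact set gives
\[
E_\eps(M_{s,\tau})\le2E_{D_0\eps}(N_k)+C\eps^2 .
\]
Together with \eqref{eq:regular}, this shows that
$\uP(E_\eps(M_{s,\tau})>a)\le3\delta+C\eps/a$. Let $\eps\to0$ and then
$\delta\to0$.
\end{proof}

\section{Spectral measures}\label{sec:spectral}

In this section $f$ is a Lipschitz function on $M$ of mean zero and norm
one. Let $\sigma=\sigma_{s,\tau}$ be its spectral measure for the
vertical flow of $N=M_{s,\tau}$. For $\alpha\in\R$ and $r>0$, put
\begin{equation}\label{eq:window}
\begin{aligned}
f_{\alpha,r}&=r\int_0^\infty e^{-(r+i\alpha)t}f\circ\phi_t\,dt,\\
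P_r(\alpha)&=\|f_{\alpha,r}\|^2
=\int\frac{r^2}{r^2+(\beta-\alpha)^2}\,d\sigma(\beta).
\end{aligned}
\end{equation}
Then $P_r(\alpha)$ is positive and nondecreasing in $r$. For an interval
$J$,
\begin{equation}\label{eq:interval}
\sigma(J)\le2P_r(\alpha)\qquad(\alpha\in J,\ |J|\le r).
\end{equation}

\subsection{Isolated frequencies}
The first lemma is a finite-time form of Veech's criterion \cite{V84}.
For $F\in L^2(N)$, write
\[
\Delta_\alpha(F)=\int_{-1}^1\bigl(\|F\circ\psi_t-F\|^2
+\|F\circ\phi_t-e^{i\alpha t}F\|^2\bigr)\,dt .
\]

\begin{lem}\label{lem:veech}
For every compact $K\subset\cM$ and $\eps>0$, there is $\delta>0$ with
the following property. If $N\in K$, $\alpha\in\R$, $\|F\|=1$ and
$\Delta_\alpha(F)\le\delta$, then some $v\in W_N\cap H^1(N;\Z)$
satisfies
\[
\Bigl\|v-\frac\alpha{2\pi}[dy]\Bigr\|_N\le\eps,\qquad
|\langle F,e_v\rangle|\ge\frac12 .
\]
\end{lem}

\begin{proof}
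Cover $N\setminus\Sigma$ by finitely many embedded open rectangles with
horizontal and vertical sides of length at most one. Zeros may lie on
their boundaries. Join any two rectangles by a chain of overlapping
rectangles, and represent a basis of $H_1(N;\Z)$ by closed chains. These
choices persist on nearby surfaces. By compactness, the number of
rectangles, the lengths of the chains, and the reciprocals of the areas
of the rectangles and overlaps are bounded on $K$.

On a rectangle $I$ with coordinates $(x,y)$, compare two values of
$Fe^{-i\alpha y}$ through a horizontal and a vertical move, and average.
This gives a constant $a_I$ with
\[
\|F-a_Ie^{i\alpha y}\|_{L^2(I)}\le C\sqrt\delta ,
\]
uniformly in $\alpha$. On an overlap, the two functions
$a_Ie^{i\alpha y}$ differ by a function of constant modulus, which is
therefore at most $C\sqrt\delta$. Since $\|F\|=1$, all $|a_I|$ are
within $C\sqrt\delta$ of one. Going around a closed chain in the class
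$\gamma$, we obtain $|\exp(i\alpha\int_\gamma dy)-1|\le C\sqrt\delta$.
So there is an integer class $v$ within $C\sqrt\delta$ of
$\frac\alpha{2\pi}[dy]\in W_N$.

As $W_N$ is rational and locally constant, integer classes outside $W_N$
are at distance at least $1/C$ from it. Thus $v\in W_N$ when $\delta$ is
small. By \eqref{eq:path}, the function $e_ve^{-i\alpha y}$ oscillates
by at most $C\sqrt\delta$ on each rectangle. Hence $F\overline{e_v}$ is
within $C\sqrt\delta$ of a constant in $L^2(I)$ for each $I$. Using the
chains again, the same holds in $L^2(N)$. This gives
$|\langle F,e_v\rangle|\ge1-C\sqrt\delta$.
\end{proof}

If $P_1(\alpha)$ is close to $P_R(\alpha)$ for a large $R$, the spectral
mass near $\alpha$ is isolated from the rest. We bound the total mass of
such frequencies by $E_\eps$.

\begin{lem}\label{lem:isolated}
Let $K\subset\cM$ be compact and $0<\eps\le1$. There are $R>1$,
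$\vartheta\in(0,1)$ and $\tau_0$ such that, whenever
$N=M_{s,\tau}\in K$ and $\tau\ge\tau_0$,
\[
\sigma\{\alpha:P_1(\alpha)\ge(1-\vartheta)P_R(\alpha)\}
\le16E_\eps(N)+C\eps .
\]
The constant $C$ depends only on $K$.
\end{lem}

\begin{proof}
Take $\delta<1$ from Lemma~\ref{lem:veech} and put
$\vartheta=\delta/28$. Let $R\ge4\pi$, let $Y$ be the set in the
statement, and put $F_\alpha=f_{\alpha,R}/P_R(\alpha)^{1/2}$. We first
show that $\Delta_\alpha(F_\alpha)\le\delta$ for most $\alpha\in Y$.

For $|t|\le1$ we have $|e^{ixt}-1|^2\le5x^2/(1+x^2)$, and hence
\[
|e^{ixt}-1|^2\frac{R^2}{R^2+x^2}
\le7\Bigl(\frac{R^2}{R^2+x^2}-\frac1{1+x^2}\Bigr).
\]
Set $x=\beta-\alpha$ and integrate against $d\sigma(\beta)$. For
$\alpha\in Y$, the vertical part of $\Delta_\alpha(F_\alpha)$ is then at
most $14\vartheta=\delta/2$.

For the horizontal part, fix $|u|\le1$ and put
$H_t=f\circ\phi_t\circ\psi_u-f\circ\phi_t$. By \eqref{eq:rect}, the maps
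$\phi_t$ and $\psi_u$ commute outside a set of area $Ct$. Also $\psi_u$
moves points by at most $e^{-\tau}$ in the metric of $M$. Thus
$\|H_t\|^2\le C_f(t+e^{-2\tau})$. By \eqref{eq:interval}, the measure
$d\sigma/P_R$ gives mass at most $2$ to each interval of length $R$. The
Sobolev inequality on these intervals gives
\[
\int|\Phi|^2\,\frac{d\sigma}{P_R}
\le C\int_\R\bigl(R^{-1}|\Phi|^2+R|\Phi'|^2\bigr)\,d\alpha .
\]
Apply this to $\Phi(\alpha)=R\int_0^\infty e^{-(R+i\alpha)t}H_t(p)\,dt$,
use Plancherel's theorem, and integrate over $p$. We obtain
\begin{align*}
\int\|F_\alpha\circ\psi_u-F_\alpha\|^2\,d\sigma(\alpha)
&\le CR\int_0^\infty(1+R^2t^2)e^{-2Rt}\|H_t\|^2\,dt\\
&\le C_f(R^{-1}+e^{-2\tau}).
\end{align*}
Integrate over $u$ and choose $R$ and $\tau_0$ large. Then
$\Delta_\alpha(F_\alpha)\le\delta$ on a set $Y'\subset Y$ with
$\sigma(Y\setminus Y')\le\eps$.

For $\alpha\in Y'$, let $v=v(\alpha)\in\Lambda$ be given by
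Lemma~\ref{lem:veech}, and put $w=v-\frac\alpha{2\pi}[dy]$. Then
\[
\|v^\perp\|_N\le\|w\|_N\le\eps,\qquad
P_R(\alpha)\le4|\langle f_{\alpha,R},e_v\rangle|^2 .
\]
Let $\beta^t_w(p)$ be the integral of $2\pi\eta_N(w)$ along the vertical
segment from $p$ to $\phi_{-t}p$. Then
\[
e^{-i\alpha t}\langle f\circ\phi_t,e_v\rangle
=\langle f,e_v\exp(i\beta_w^t)\rangle .
\]
By \eqref{eq:path}, Lemma~\ref{lem:bessel}(2) applies with $L=C(1+t)$
and $\rho=1$. So the last expression has modulus at most
$c_v(N)+\eps b_v(t)$, where $(b_v(t))_v$ is independent of $\alpha$ and
has $\ell^2$ norm at most $Ce^{Ct}$. We may assume $R\ge2C$. Then
$b_v=R\int_0^\infty e^{-Rt}b_v(t)\,dt$ has $\ell^2$ norm at most $2C$,
and
\[
P_R(\alpha)\le8c_v(N)^2+8\eps^2b_v^2 .
\]
The points $\alpha\in Y'$ with a given $v(\alpha)$ lie in an interval of
length $4\pi\eps\le R$. By \eqref{eq:interval}, this interval has
measure at most $16c_v(N)^2+16\eps^2b_v^2$. Summing over $v$ proves the
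lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spectral}}

\begin{proof}
If $\theta$ is the direction of $(-s,1)$, then
$\sigma_{s,\tau}=\sigma_\theta^{(\tau+c)}$ with
$c=\frac12\log(1+s^2)$. Since $Q_r\le3$ on probability measures and we
may rotate $M$, it suffices to prove that
\begin{equation}\label{eq:spectral}
\lim_{r\to0}\uE\,Q_r(\sigma_{s,\tau})=0 .
\end{equation}

Extend $\uP$ and $\uE$ by choosing $\alpha$ according to $\sigma_{s,0}$.
Let $p(\tau)$ be the value $P_{e^{-\tau}}(\alpha)$ for $\sigma_{s,0}$.
It is nonincreasing in $\tau$, and $p(\tau-\log r)$ is the value
$P_r(e^\tau\alpha)$ for $\sigma_{s,\tau}$.

Fix $\delta>0$. In Lemma~\ref{lem:isolated}, take $K$ large and then
$\eps$ small. By \eqref{eq:visits} and Proposition~\ref{prop:energy}, we
obtain $m=\log R$ and $\vartheta$ such that
\[
\uP\bigl(p(\tau)\ge(1-\vartheta)p(\tau-m)\bigr)\le\delta .
\]
The same bound holds after any fixed shift of $\tau$. Choose $n$ with
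$(1-\vartheta)^n<\delta$. If $p(\tau+2nm)\ge\delta p(\tau)$, then at
least $n$ of the ratios
\[
p(\tau+jm)/p(\tau+(j-1)m),\qquad1\le j\le2n,
\]
are at least $1-\vartheta$. By Markov's inequality, this event has upper
probability at most $2\delta$. Consequently
\begin{equation}\label{eq:ratio}
\uE\int\frac{P_r}{P_1}\,d\sigma_{s,\tau}\le3\delta
\qquad(r\le e^{-2nm}).
\end{equation}

Write $\sigma=\sigma_{s,\tau}$. We have $P_1\le CP_1(k)$ on $[k,k+2]$,
and $\sum_kP_1(k)\le C$. By \eqref{eq:interval},
\[
\int_{[k,k+2]}\frac{P_r}{P_1}\,d\sigma
\ge\frac{Q_{r,k}(\sigma)^2}{CP_1(k)} .
\]
The Cauchy--Schwarz inequality gives
$Q_r(\sigma)^2\le C\int(P_r/P_1)\,d\sigma$ with an absolute constant.
Thus \eqref{eq:spectral} follows from \eqref{eq:ratio}.
\end{proof}

\section{Pairs of separatrices}\label{sec:pairs}

\subsection{Typical surfaces in the orbit closure}

\begin{lem}\label{lem:typical}
For $\nu$-almost every $N$, some pair of adjacent upward separatrices is
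quasi-generic.
\end{lem}

\begin{proof}
For a fixed nonzero integer class $v$, the condition $v\in\Taut(N)$ is
real analytic in a chart of $\cM$. It does not hold identically, because
the chart meets $GM$. So almost every $N$ has no circle factor, and in
particular is not a torus cover. By Remark~\ref{rem:wm}(1) and the
rotation invariance of $\nu$, the vertical flow of almost every $N$ is
weakly mixing. Almost every $N$ also has a dense orbit and no vertical
saddle connection.

Call an adjacent pair on such a surface \emph{admissible} if
$(N,\gamma_1(t),\gamma_2(t))$ has a dense orbit in $\cM^{*2}$ for almost
every $t>0$. Admissible pairs exist. Indeed, in the notation of
Theorem~\ref{thm:marked}, take an adjacent pair at a zero lying over a
zero of $N_{\min}$. Its images are distinct upward separatrices, so
$\chi\gamma_1(t)\ne\chi\gamma_2(t)$ for $t>0$. If $\iota$ has derivative
$-1$, the equality $\iota\chi\gamma_1(t)=\chi\gamma_2(t)$ would force
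$\gamma_2(2t)\in\Sigma$, which is excluded. Finally, each $\gamma_i$
meets $Z$ only finitely often.

Choose $N$ according to $\nu$, and then an admissible pair uniformly.
Let $m_t$ be the law of $(N,\gamma_1(t),\gamma_2(t))$. It is invariant
under the unipotent group fixing vertical vectors, and
$(g_{-\tau})_*m_t=m_{e^\tau t}$. For almost every $t$, and hence for
every $t$, it is carried by points with dense orbit. Apply
\eqref{eq:emm} to these points, after conjugating by $r_{\pi/2}$, and
integrate against $m_1$. This gives
\begin{equation}\label{eq:annealed}
\frac1T\int_0^Tm_{e^\tau}\,d\tau\longrightarrow\nu^{*2}.
\end{equation}

Let $\Psi\in C_c(\cM^{*2})$, let $\Psi_N$ be the function it induces on
$N^2$, and put $I(N)=\int\Psi_N\,d(\mu\times\mu)$. For $S>0$, the
function
\[
\Psi^S(N,p,q)=\Bigl|\frac1S\int_0^S\Psi_N(\phi_tp,\phi_tq)\,dt-I(N)\Bigr|
\]
is bounded and continuous $\nu^{*2}$-almost everywhere. With $\lambda_R$
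as in \eqref{eq:empirical},
\[
\E|\lambda_R(\Psi_N)-I(N)|
\le\int_0^1m_{uR}(\Psi^S)\,du+2S\|\Psi\|_\infty/R .
\]
Put $R=e^\tau$ and average over $\tau\in[0,T]$. By \eqref{eq:annealed},
the right side tends to $\nu^{*2}(\Psi^S)$. By weak mixing, this tends
to zero as $S\to\infty$. So the averages of the left side tend to zero.
Using a countable dense set of functions $\Psi$, we find $R_j\to\infty$
such that almost surely $\lambda_{R_j}(\Psi_N)\to I(N)$ for all $\Psi$.

Let $\lambda$ be a weak limit point of $(\lambda_{R_j})$ on $N^2$. Its
average over the finite group generated by the flip and the translation
automorphisms of $N$ is $\mu\times\mu$. Hence $\lambda\ll\mu\times\mu$.
So each $\phi_t\times\phi_t$ is continuous $\lambda$-almost everywhere,
and $\lambda$ is invariant. Ergodicity of $\mu\times\mu$ gives
$\lambda=\mu\times\mu$.
\end{proof}

\subsection{Oscillating test functions}
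Let $d_1$ be the $1$-Wasserstein distance for the flat metric on $N^2$.
The next lemma assumes no modulus of continuity in the vertical
direction.

\begin{lem}\label{lem:transfer}
Fix a stratum, $0<r\le1$ and $\eps>0$. There are $\delta>0$ and $R_0$
with the following property. Let $N$ be in the stratum, and let $f,f'$
be continuous functions bounded by one and $1$-Lipschitz along
horizontal segments. Suppose that two infinite upward separatrices
satisfy $d_1(\lambda_R,\mu\times\mu)<\delta$ for some $R\ge R_0$. Then
\[
\Bigl|\int f\otimes\overline{f'}\,d\lambda_R\Bigr|
\le C_1Q_r(\sigma)^{1/2}+\eps ,
\]
where $\sigma$ is the spectral measure of $f$ and $C_1$ is absolute.
\end{lem}

\begin{proof}
Define $f_\alpha=f_{\alpha,1}$ and $f'_\alpha=f'_{\alpha,1}$ by
\eqref{eq:window}, at every point with an infinite forward trajectory.
By Plancherel's theorem,
\begin{equation}\label{eq:planch}
\int_\R f_\alpha(p)\overline{f'_\alpha(q)}\,d\alpha
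=2\pi\int_0^\infty e^{-2t}f(\phi_tp)\overline{f'(\phi_tq)}\,dt .
\end{equation}
Likewise, $\int|f_\alpha(p)|^2\,d\alpha$ and
$\int|f'_\alpha(q)|^2\,d\alpha$ are at most $\pi$. Put $S=1/r$ and
\[
\Theta(p,q)=\int_\R\Bigl|\frac1S\int_0^S
f_\alpha(\phi_tp)\overline{f'_\alpha(\phi_tq)}\,dt\Bigr|\,d\alpha\le\pi .
\]
Flowing for time $t$ changes $\lambda_R$ by at most $2t/R$ in total
variation. Hence \eqref{eq:planch} gives
\begin{equation}\label{eq:first}
\pi\Bigl|\int f\otimes\overline{f'}\,d\lambda_R\Bigr|
\le\int\Theta\,d\lambda_R+CS/R .
\end{equation}

We next replace $\lambda_R$ by $\mu\times\mu$. Let $0<\rho<1<L$. Call
$p$ \emph{clear} if the rectangle $[-\rho,\rho]\times[-\rho,S+L+\rho]$
developed at $p$ avoids $\Sigma$. By \eqref{eq:rect}, the other points
have area at most $C\rho(S+L)$. If $p$ is clear and $d(p,p')<\rho$, then
$p'=\psi_x\phi_yp$ with $|x|,|y|<\rho$, and
\[
|f(\phi_tp')-f(\phi_{t+y}p)|\le\rho\qquad(0\le t\le S+L).
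\]
For $0\le t\le S$, the functions $f_\alpha(\phi_tp')$ and
$e^{i\alpha y}f_\alpha(\phi_tp)$ of $\alpha$ are the Fourier transforms
of
\[
u\mapsto\mathbf 1_{u>0}\,e^{-u}f(\phi_{t+u}p'),\qquad
u\mapsto\mathbf 1_{u>-y}\,e^{-u-y}f(\phi_{t+u+y}p).
\]
So their distance in $L^2(d\alpha)$ is at most $C(\sqrt\rho+e^{-L})$.
The same holds for $f'$. The factor $e^{i\alpha y}$ does not depend on
$t$, and disappears under the modulus in $\Theta$. Thus
\[
|\Theta(p',q')-\Theta(p,q)|\le C(\sqrt\rho+e^{-L})
\]
whenever $p,q$ are clear and $p',q'$ are within $\rho$ of them. A
coupling of $\mu\times\mu$ and $\lambda_R$ of cost less than $\delta$
now gives
\begin{equation}\label{eq:second}
\int\Theta\,d\lambda_R\le\int\Theta\,d(\mu\times\mu)
+C\bigl(\sqrt\rho+e^{-L}+\rho(S+L)+\delta/\rho\bigr).
\end{equation}

Let $\sigma'$ be the spectral measure of $f'$. For fixed $\alpha$, the
time average in $\Theta$ has squared $L^2(\mu\times\mu)$ norm at most
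\[
\iint\min\Bigl\{1,\frac{4r^2}{(\beta-\beta')^2}\Bigr\}
\frac{d\sigma(\beta)}{1+(\beta-\alpha)^2}\,
\frac{d\sigma'(\beta')}{1+(\beta'-\alpha)^2}.
\]
For fixed $\beta'$, the minimum is dominated by a combination of
indicators of intervals of length $r$, with coefficients of sum at most
$C$. Each such interval lies in some $[k,k+2]$. So the double integral
is at most
\[
C\|f'_\alpha\|^2\sum_k\frac{Q_{r,k}(\sigma)}{1+(k-\alpha)^2}.
\]
Take square roots and apply the Cauchy--Schwarz inequality in $\alpha$.
We get $\int\Theta\,d(\mu\times\mu)\le CQ_r(\sigma)^{1/2}$. It remains
to choose $L$, $\rho$, $\delta$ and $R_0$, in this order, so that the
errors in \eqref{eq:first} and \eqref{eq:second} have sum at most
$\eps$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:equiv} and
Corollary~\ref{cor:billiards}}\label{sec:proofs}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:equiv}}]
$(1)\Rightarrow(2)$. As we may rotate $M$, it is enough to treat the
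vertical flow of $h_sM$ for almost every $s\in[0,1]$. We discard the
countably many $s$ with a vertical saddle connection.

Choose functions $\Phi_1,\Phi_2,\ldots$ which, together with the
constants, span a dense subspace of $C(M^2)$. We take each $\Phi_i$ of
the form $f_i\otimes\overline{f_i'}$ or $\overline{f_i'}\otimes f_i$,
where $f_i,f_i'$ are $1$-Lipschitz and bounded by one, and $f_i$ has
mean zero. On every $M_{s,\tau}$, these functions remain $1$-Lipschitz
along horizontal segments. Let $\sigma^i_{s,\tau}$ be the spectral
measure of $f_i$ on $M_{s,\tau}$.

Fix $n\ge1$. By \eqref{eq:spectral}, there is $r$ such that the
condition
\begin{equation}\label{eq:good}
C_1Q_r(\sigma^i_{s,\tau})^{1/2}\le1/n\qquad(1\le i\le n)
\end{equation}
fails with upper probability less than $2^{-n}$. Take $\delta$ and
$R_0\ge n$ from Lemma~\ref{lem:transfer}, with $\eps=1/n$. Let
$\mathcal O$ be the set of $N\in\cM$ on which, for some $R\ge R_0$, some
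adjacent upward separatrices avoid $\Sigma$ during $(0,R]$ and satisfy
$d_1(\lambda_R,\mu\times\mu)<\delta$. Such segments, the metric and the
area vary continuously with $N$, so $\mathcal O$ is open. By
Lemma~\ref{lem:typical}, $\nu(\mathcal O)=1$.

By \eqref{eq:visits}, there is $\tau\ge0$ such that \eqref{eq:good}
holds and $M_{s,\tau}\in\mathcal O$ for all $s$ outside a set of measure
$2^{-n}$. For these $s$, apply Lemma~\ref{lem:transfer} on
$M_{s,\tau}$. Time $R$ on this surface is time $e^\tau R$ on $h_sM$. So
some adjacent pair on $h_sM$ satisfies
\[
|\lambda_{R'}(\Phi_i)|\le2/n\qquad(1\le i\le n)
\]
for some $R'\ge n$. By the Borel--Cantelli lemma, for almost every $s$
this holds for all large $n$. There are finitely many adjacent pairs, so
one of them occurs for infinitely many $n$. That pair is quasi-generic.

$(2)\Rightarrow(3)$. Let $O_n$ be the set of directions in which, for
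some adjacent pair and some $R$, the arc
$\{(\gamma_1(t),\gamma_2(t)):0<t\le R\}$ is nonsingular and its open
$1/n$-neighborhood is $M^2$. This set is open, and by (2) it has full
measure. Remove the countably many directions of saddle connections from
$\bigcap_nO_n$. What remains is residual and has full measure. In each
remaining direction one of the finitely many adjacent pairs is dense,
and Proposition~\ref{prop:criterion} applies.

$(3)\Rightarrow(4)$ is immediate.

$(4)\Rightarrow(1)$. A circle factor maps every directional flow
continuously onto a linear flow on $\R/\Z$, possibly stationary. Such a
flow is not topologically mixing.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:billiards}}]
Apart from finitely many directions, the billiard flow on an invariant
surface is the directional flow on the unfolding of $P$. Some vertices
may unfold to regular points. Discarding the trajectories through these
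points does not affect topological mixing. In cases (1) and (2) the
unfolding has a circle factor. In all other cases it has none, by the
classification of polygons in \cite[Section~1.2]{ACF24}. Now apply
Theorem~\ref{thm:equiv}.
\end{proof}

\section{Questions}\label{sec:questions}

\subsection{Equidistribution}
Both \eqref{eq:emm} and Theorem~\ref{thm:spectral} involve an average
over scales. For this reason we obtain convergence of $\lambda_R$ only
along a sequence.

\begin{problem}
Let $M$ have no circle factor. In almost every direction, is there an
adjacent pair with $\lambda_R\to\mu\times\mu$ as $R\to\infty$?
\end{problem}

\subsection{Individual directions}
On each translation surface, the weakly mixing directions and the
topologically mixing directions agree up to a null set, by
Theorem~\ref{thm:equiv} and \cite{ACF24}. Our proof does not compare the
two properties in a given direction.

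\begin{problem}
Is every weakly mixing translation flow without saddle connections
topologically mixing?
\end{problem}

By Proposition~\ref{prop:criterion}, a counterexample could have no pair
of adjacent separatrices that is dense in the square.

\end{document}
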